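\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,a4,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{Amenable locally compact groups of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the amenable locally compact groups that act geometrically on a geodesically complete CAT(0) space. This extends the Azencott--Wilson description of homogeneous manifolds of nonpositive curvature. For totally disconnected groups and for metabelian groups, the answer holds without assuming geodesic completeness.

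For instance, an amenable totally disconnected group is CAT(0) if and only if it has an open normal subgroup, compacted by some element, with finitely generated virtually abelian quotient. The main step is the construction of the spaces, in arbitrary rank.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a locally compact (LC) group. An action of $G$ on a proper metric space is {\bf geometric} if it is continuous, isometric, proper and cocompact. The group is {\bf CAT(0)} if it acts geometrically on some proper CAT(0) space. Such a space is {\bf geodesically complete} if every geodesic segment extends to a line. Our purpose is to describe the amenable CAT(0) groups.

Several cases are understood. The unimodular ones act geometrically on a Euclidean space \cite{AB,CM2}. The simply transitive isometry groups of Hadamard manifolds were determined by Azencott--Wilson \cite{AW} and Alekseevskii \cite{Al}, after Heintze \cite{He} had treated negative curvature. The amenable hyperbolic LC groups were determined by Caprace, Cornulier, Monod and Tessera \cite{CCMT}, who made them act on ``millefeuille'' spaces. General necessary conditions are due to Caprace \cite{Ca} and Caprace--Monod \cite{CM2}. The geodesically complete spaces with a cocompact amenable group are classified in \cite{CM3}, provided the full isometry group fixes no point at infinity. What was missing is a general existence theorem: beyond manifolds and rank one, the examples we know of in the literature come from buildings and products.

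We begin with the totally disconnected case, where the answer is simplest. Say that $h\in G$ {\bf expands} a closed, totally disconnected normal subgroup $N$ if $N$ is the increasing union of the subgroups $h^k\Omega h^{-k}$, for some compact open subgroup $\Omega$ of $N$. In other words, $h^{-1}$ acts as a compacting automorphism.

\begin{thm}\label{td}
For an amenable, totally disconnected LC group $G$, the following are equivalent:
\begin{enumerate}[(i)]
\item $G$ is CAT(0);
\item $G$ acts geometrically on a geodesically complete proper CAT(0) space, obtained by gluing copies of a Euclidean space;
\item $G$ has an open normal subgroup $N$, expanded by some element, such that $G/N$ is finitely generated and virtually abelian.
\end{enumerate}
\end{thm}

See \S\ref{s-td}. When $G/N\simeq\Z$, the space is the Bass--Serre tree of an ascending HNN extension. No linearity or solvability is required of $N$.

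\begin{cor}\label{padic}
Let $\mathbf{U}\rtimes\mathbf{T}$ be an algebraic $\Q_p$-group, with $\mathbf{U}$ unipotent and $\mathbf{T}$ a split torus. Its group of $\Q_p$-points is CAT(0) if and only if the weights of $\mathbf{T}$ on the Lie algebra of $\mathbf{U}$ lie in an open half-space.
\end{cor}

Our starting point was Cornulier's study \cite{Co} of LC modules and metabelian groups. He attaches to a compactly generated metabelian group $G$ its Bieri--Strebel cone $\Gamma(G)\subseteq\Hom(G,\R)$, and shows that $G$ is compactly presentable exactly when this cone contains no line. The same cone detects nonpositive curvature. (An LC group is {\bf locally elliptic} if each compact subset lies in a compact subgroup.)

\begin{cor}\label{metab}
Let $G$ be a compactly generated, totally disconnected metabelian group such that $\overline{[G,G]}$ is locally elliptic. Then $G$ is CAT(0) if and only if $\Gamma(G)\smallsetminus\{0\}$ lies in an open half-space.
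\end{cor}

We now pass to arbitrary LC groups.

\begin{defn}
A {\bf contracting decomposition} of $G$ is a pair $(N,L)$ of closed subgroups such that
\begin{itemize}
\item $N$ is normal, $G=NL$, and $K=N\cap L$ is compact;
\item $L$ acts geometrically on a Euclidean space $E$;
\item for some $h\in L$, we have $h^{-k}nh^kK\to K$ in $N/K$ when $k\to+\infty$, uniformly for $n$ in compact subsets of $N$.
\end{itemize}
\end{defn}

Let $\Lambda$ be the largest closed normal locally elliptic subgroup of $N$. Then $N/\Lambda$ is the semidirect product of a simply connected nilpotent Lie group $S$ with the image of $K$ (Lemma \ref{real}). Under an open subgroup $L_1$ of finite index in $L$, the Lie algebra of $S$ splits as $\s=\bigoplus\s_\alpha$. Here the {\bf weights} $\alpha$ are homomorphisms $L_1\to\R$, and the eigenvalues of $l\in L_1$ on $\s_\alpha$ have modulus $e^{\alpha(l)}$ (Lemma \ref{weights}). The next two conditions are those of Azencott and Wilson, restated in this setting.
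\begin{enumerate}[({AW}1)]
\item For each weight $\alpha$, the operators $\Ad(l)|_{\s_\alpha}$ with $l\in L_1$ and $|\alpha(l)|\le 1$ form a bounded set.
\item Each $\s_\alpha$ is the sum of two subspaces. The first is $L_1$-invariant, and $L_1$ acts on it by similarities for some scalar product. The second commutes with $\s_\beta$ for every weight $\beta$ not proportional to $\alpha$.
\end{enumerate}

\begin{thm}\label{main}
Let $G$ be an amenable LC group.
\begin{enumerate}
\item $G$ acts geometrically on a geodesically complete proper CAT(0) space if and only if it has a contracting decomposition satisfying {\rm(AW1)} and {\rm(AW2)}.
\item If $G$ is CAT(0), then it has a contracting decomposition satisfying {\rm(AW1)}.
\end{enumerate}
\end{thm}

Condition (AW2) is automatic when $S$ is abelian. This is the case if $G$ is metabelian, because $S$ is generated by commutators with $h$. So \emph{a metabelian LC group is CAT(0) if and only if it has a contracting decomposition satisfying} (AW1). One question remains open: we do not determine whether a group satisfying (AW1) but not (AW2) can act geometrically on a CAT(0) space that is not geodesically complete (Example \ref{dual}).

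The space is constructed in \S\ref{s-cons}, by gluing copies of a Hadamard manifold along intersections of horoballs. In rank one this is the millefeuille construction. Two points make it work in higher rank. First, we stretch the metric of $E$ until all weights make acute angles, so that the horoballs stay convex after each gluing. Second, we take as point stabilizers the intersections of large polyhedral families of conjugates of a compact open subgroup. An index computation, based on Willis's theory of flat groups, shows that the space then looks locally as if the root groups commuted.

Part (2) is proved in \S\ref{s-nec}. It is a short deduction from the Levi decomposition of \cite{CM2}, and is close to the analysis of boundaries in \cite{CM3}. The necessity of (AW2) is proved in \S\ref{s-gc}, by finding inside the space a convex Riemannian manifold of low regularity.

\section{Basic facts}

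We use \cite{BH} for CAT(0) geometry and \cite{CH} for LC groups. Recall that displacement functions are convex, and that any four points of a CAT(0) space satisfy
\begin{equation}\label{quad}
d_{13}^2+d_{24}^2\le d_{12}^2+d_{23}^2+d_{34}^2+d_{41}^2.
\end{equation}

\subsection{Groups acting on a Euclidean space}

Let $L$ act geometrically on $E$. We choose an origin $0$, view $E$ as a vector space, and write $\vec l$ for the linear part of $l\in L$. The group $L$ is amenable and has polynomial growth. A locally elliptic normal subgroup acts trivially on $E$, since its fixed set is a nonempty $L$-invariant affine subspace.

\begin{lem}\label{forms}
Let $L_1$ be open of finite index in $L$, and $\alpha:L_1\to\R$ a continuous homomorphism. There is a unique linear form on $E$, again denoted by $\alpha$, such that $\alpha(lx)=\alpha(x)+\alpha(l)$ for all $l\in L_1$ and $x\in E$.
\end{lem}
\begin{proof}
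A partition of unity gives a smooth function $f$ with $f(lx)=f(x)+\alpha(l)$. Its differential is invariant, hence bounded. Let $f_r(x)$ be the mean of $f$ on the ball of radius $r$ about $x$. Then $f_r$ satisfies the same equation, and $df_r$ is bounded and $O(1/r)$-Lipschitz. So $f_r-f_r(0)$ subconverges to the required form. Uniqueness follows from cocompactness.
\end{proof}

\begin{lem}\label{weights}
Let $V$ be a continuous finite-dimensional real representation of $L$. There are an open normal subgroup $L_1$ of finite index and an $L_1$-invariant decomposition $V=\bigoplus V_\alpha$, indexed by homomorphisms $\alpha:L_1\to\R$, such that the eigenvalues of $l\in L_1$ on $V_\alpha$ have modulus $e^{\alpha(l)}$. The group $L$ permutes the $V_\alpha$, and for some constants $C,d$ we have
\begin{equation}\label{norm}
\|l|_{V_\alpha}\|\le C(1+|l0|)^de^{\alpha(l)}\qquad(l\in L_1).
\end{equation}
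\end{lem}
\begin{proof}
Since $L$ is amenable, some $L_1$ preserves a flag and acts by similarities on its successive quotients \cite{Mo}. To separate the quotients with distinct ratio characters, it suffices to show that a continuous affine action of $L_1$ by similarities, not all isometric, has a fixed point. Otherwise, there would be two contractions with distinct fixed points. High powers of them generate a uniformly discrete free subsemigroup, contradicting polynomial growth.

The $V_\alpha$ are determined by their defining property, so $L$ permutes them. On $V_\alpha$, the representation $l\mapsto e^{-\alpha(l)}l$ is block triangular with orthogonal diagonal blocks, which gives \eqref{norm}.
\end{proof}

\subsection{The real part of a contracting decomposition}

Let $(N,L)$ be a contracting decomposition. Then $G$ is $\sigma$-compact, and it acts on $E$ through $G/N\simeq L/K$. We keep the letter $K$ for the images of $K$ in quotients of $N$. The following is a variant of results in \cite[\S6]{CCMT}.

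\begin{lem}\label{real}
We have $N/\Lambda=S\rtimes K$, where $S$ is a simply connected nilpotent Lie group, normalized by $L$ and contracted by $h^{-1}$. Moreover $N=N^\circ\Lambda K$, the group $\Lambda\cap N^\circ$ is compact, and the map $N\to N/\Lambda\times N/N^\circ$ is proper.
\end{lem}
\begin{proof}
Every compact subset of $N/N^\circ$ is conjugated by a power of $h$ into a compact open subgroup containing $K$. So $N/N^\circ$ is locally elliptic.

Suppose first that $\Lambda=1$. Then $N^\circ$ has no nontrivial compact normal subgroup. By Yamabe's theorem, an open subgroup of $N$ has a compact normal subgroup $C$ with Lie quotient; $C$ centralizes $N^\circ$, and $CN^\circ$ is open. Let $Z$ be the centralizer of $N^\circ$. A compactly generated open subgroup of $Z$ has cocompact center, so the union of its compact subgroups is a compact subgroup \cite{GM}. Hence the union of the compact subgroups of $Z$ is a closed locally elliptic normal subgroup of $N$. Thus $C=1$, and $N$ is a Lie group.

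The manifold $N/K$ is connected, by contraction, and $K$ acts faithfully on it. So the Killing form of $N$ is negative definite on the Lie algebra $\mathfrak k$ of $K$. Let $\s$ be the orthogonal of $\mathfrak k$; it is $L$-invariant. The equivariant map $v\mapsto\exp(v)K$ from $\s$ to $N/K$ is a local diffeomorphism at $0$. Hence $h^{-1}$ contracts $\s$, and this map is a diffeomorphism. As $h$ acts orthogonally on $\mathfrak k$, the space $\s$ is the whole contracted subspace, and so is a nilpotent ideal. Take $S=\exp\s$.

In general, apply this to $N/\Lambda$. The group $N^\circ$ maps onto the identity component of the Lie group $N/\Lambda$, so $N^\circ\Lambda$ is open and $N=N^\circ\Lambda K$. The subgroup $\Lambda\cap N^\circ$ is compact, being closed, normal and locally elliptic in a connected group. The last map thus has compact kernel and open image.
\end{proof}

We fix $L_1$ as in Lemma \ref{weights} for $V=\s$, and replace $h$ by a power lying in $L_1$. Then $\alpha(h)>0$ for every weight, and $[\s_\alpha,\s_\beta]\subseteq\s_{\alpha+\beta}$. By Lemma \ref{forms}, weights can be viewed as linear forms on $E$.

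\subsection{A curvature formula}

Let $\s=\bigoplus\s^i$ be a vector space decomposition and let $\lambda_i$ be linear forms on $E$. Endow $S\times E$ with the metric $g_x+dx^2$, where $g_x$ is left-invariant on $S$ and is an orthogonal sum $\bigoplus g^i(\lambda_i(x))$. Each $g^i$ is a smooth one-parameter family of scalar products on $\s^i$. Define $Q_i$ by $(g^i)'=2g^i(Q_i\,\cdot,\cdot)$. For $a\in E$, put $Q_a=\bigoplus\lambda_i(a)Q_i$ and
\[\delta_a(v,v')=[Q_av,v']+[v,Q_av']-Q_a[v,v'].\]
Let $\nabla^S$ be the connection of $(S,g_x)$, and $k^S(v,v')=\la R^S(v,v')v',v\ra$.

\begin{lem}\label{curv}
Let $a,a'\in E$ and $v,v'\in\s$, and put $w_i=\lambda_i(a)v'_i-\lambda_i(a')v_i$. For $u=a+v$ and $u'=a'+v'$, we have $\la R(u,u')u',u\ra=k_2+k_3+k_4$, where
\begin{align*}
k_2&=-\textstyle\sum_i\la(Q_i'+Q_i^2)w_i,w_i\ra,\\
k_3&=2\la\delta_{a'}(v,v'),v\ra-2\la\delta_a(v,v'),v'\ra-2\la\nabla^S_{\sum Q_iw_i}v,v'\ra,\\
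k_4&=k^S(v,v')-\textstyle\sum_e\big(\la Q_ev,v\ra\la Q_ev',v'\ra-\la Q_ev,v'\ra^2\big),
\end{align*}
and $e$ ranges over an orthonormal basis of $E$.
\end{lem}
\begin{proof}
The connection is given by $\nabla_aa'=0$, $\nabla_av=\nabla_va=Q_av$ and $\nabla_vv'=\nabla^S_vv'-\sum_e\la Q_ev,v'\ra e$. Hence $R(a,a')=0$ and $R(a,v)a'=(\partial_aQ_{a'}+Q_aQ_{a'})v$. This gives $k_2$ as the part of degree $2$ in $(v,v')$. The part of degree $4$ is given by the Gauss equation. The part of degree $3$ is $2\la R(v,v')a',v\ra-2\la R(v,v')a,v'\ra$, where
\[R(v,v')a=\nabla^S_v(Q_av')-\nabla^S_{v'}(Q_av)-Q_a[v,v'].\]
As $Q_a$ is symmetric, the Koszul formula yields
\[\la R(v,v')a,v'\ra=\la\delta_a(v,v'),v'\ra+\la\nabla^S_{Q_av'}v,v'\ra.\]
Exchanging $v$ and $v'$ gives $\la R(v,v')a',v\ra=\la\delta_{a'}(v,v'),v\ra+\la\nabla^S_{Q_{a'}v}v,v'\ra$. Finally $Q_av'-Q_{a'}v=\sum Q_iw_i$.
\end{proof}

\section{Construction of the space}\label{s-cons}

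In this section, $(N,L)$ is a contracting decomposition of $G$ satisfying (AW1) and (AW2). We prove the ``if'' part of Theorem \ref{main}(1).

\subsection{Roots}

Write $T=N/N^\circ$. The scale $s(l)$ of an automorphism $l$ of $T$ is the minimum of the index $[l(U):l(U)\cap U]$ over compact open subgroups $U$. A subgroup attaining it is {\bf minimizing} for $l$.

\begin{thm}[Willis \cite{W1,W2,W3}, Shalom--Willis \cite{SW}; see also \cite{BSW}]\label{willis}
Let $H$ be a group of automorphisms of a totally disconnected LC group $T$. Suppose that $H$ has a normal subgroup stabilizing a compact open subgroup, with finitely generated nilpotent quotient. Then some compact open subgroup is minimizing for all elements of $H$. Moreover, there are distinct epimorphisms $\rho_1,\dots,\rho_q:H\to\Z$, integers $t_j\ge2$, and closed $H$-invariant subgroups $T_j$, with the following properties.
\begin{enumerate}
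\item We have $s(l)=\prod_jt_j^{\max(\rho_j(l),0)}$ for $l\in H$. The set of {\bf roots} $\rho_j$ depends only on the action of $H$.
\item $T_j$ is the union of the $H$-images of a compact open subgroup $U_j$ of $T_j$. If $\rho_j(l)\ge0$, then $l(U_j)$ contains $U_j$ with index $t_j^{\rho_j(l)}$.
\item If $W$ is minimizing for $l$, if $x\in W$, and if $(l^{-k}(x))_{k\ge0}$ is bounded, then $x\in l(W)$.
\end{enumerate}
\end{thm}

Let $L^\natural$ be the preimage of the identity component of the image of $L$ in $\mathrm{Isom}(E)$. It is open, contains $K$, and is compact modulo $L^\circ$. Since $L^\circ$ acts trivially on $T$, the group $L^\natural$ stabilizes a compact open subgroup. The quotient $L/L^\natural$ is finitely generated of polynomial growth, hence virtually nilpotent. So Theorem \ref{willis} applies to a normal subgroup $H\supseteq L^\natural$ of finite index in $L$. We can suppose that $h\in H$.

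Let $U$ be minimizing for $H$. It is normalized by $K$, and $UK$ is again minimizing, so we can suppose that $K\subseteq U$. Then $h^{-k}Uh^k\subseteq U$ for large $k$, whence $\rho_j(h)\ge0$. If we had $\rho_j(h)=0$, all the groups $lU_jl^{-1}$ with $l\in H$ would be normalized by $h$, hence contained in $K$. This is absurd, so $\rho_j(h)>0$. In particular, distinct roots are not proportional.

View the roots as linear forms on $E$. Together with the weights, they form a finite set, invariant under the linear parts of $L$ and positive on $h0$. Averaging $h0$, we get an invariant vector $\xi$ on which they are all positive. Now add to the scalar product of $E^*$ a large multiple of $(\lambda,\mu)\mapsto\lambda(\xi)\mu(\xi)$. The group $L$ still acts isometrically, and
\begin{equation}\label{acute}
\la\lambda,\mu\ra>0\quad\text{whenever each of $\lambda,\mu$ is a root or a weight.}
\end{equation}
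We use this metric from now on, and write $\lambda^\sharp\in E$ for the vector dual to $\lambda$.

\subsection{The manifold}

The group $G/\Lambda$ is the semidirect product of $S$ with the image of $L$. It acts on $M=S\times E$: the group $S$ by left translations, and $l\in L$ by $(s,x)\mapsto(lsl^{-1},lx)$. Let $\pi:M\to E$ be the projection.

The next proof follows the method of \cite{He,AW}. We give it because we need both $L$-invariance and the prescribed metric on $E$.

\begin{prop}\label{manifold}
There is a $G$-invariant metric $g_x+dx^2$ making $M$ a Hadamard manifold. For each root $\rho$ and each $x\in E$, the ray $t\mapsto(1,x+t\rho^\sharp/|\rho|)$ has Busemann function $-\rho\circ\pi/|\rho|$, up to an additive constant.
\end{prop}
\begin{proof}
Let $B$ be the closure of the image of $L_1$ in $\mathrm{GL}(\s_\alpha)$. By (AW1), $\alpha$ extends to a proper homomorphism $B\to\R$. So conjugacy classes in $B$ are bounded, and $h$ generates a cocompact subgroup. The Jordan decomposition writes $\Ad(h)|_{\s_\alpha}$ as the commuting product of an elliptic operator and $\exp(\alpha(h)D_\alpha)$, with $D_\alpha=1+\nu_\alpha$ and $\nu_\alpha$ nilpotent. An endomorphism with bounded conjugates under $\la h\ra$ commutes with $\nu_\alpha$. Hence $b\mapsto e^{-\alpha(b)D_\alpha}b$ is a homomorphism on $B$. It is bounded on $\la h\ra$, and therefore bounded.

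Put $D(x)=\bigoplus\alpha(x)D_\alpha$ and $\nu=\bigoplus\nu_\alpha$. For $l\in L_1$, we have just seen that $e^{D(l0)}$ is the product of the hyperbolic and unipotent parts of $\Ad(l)$. So $D(l0)$ is a derivation, and by linearity so is every $D(x)$. Uniqueness of the Jordan decomposition shows that, for all $l\in L$, the operator $\Ad(l)$ commutes with $\nu$ and conjugates $D(x)$ to $D(\vec lx)$. Thus $\kappa(l)=e^{-D(l0)}\Ad(l)$ defines a homomorphism on $L$, with bounded image commuting with $\nu$.

Let $\mathfrak c_\alpha$ be the set of elements of $\s_\alpha$ commuting with all $\s_\beta$, for $\beta$ not proportional to $\alpha$. It is $\nu$-invariant. By (AW2), it has a complement $\mathfrak d_\alpha\subseteq\Ker(\nu_\alpha)$, and we can choose these complements so that $\kappa(L)$ permutes them. Take a $\kappa(L)$-invariant scalar product for which all the $\mathfrak c_\alpha$ and $\mathfrak d_\alpha$ are orthogonal. Replacing it by $\sum_{j\ge0}\varepsilon^{-2j}\la\nu^j\cdot,\nu^j\cdot\ra$, we get $\|\nu\|\le\varepsilon$. Multiplying it by a large constant then makes the norm $\beta$ of the Lie bracket as small as we wish.

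Set $g_x=\la e^{-D(x)}\cdot,e^{-D(x)}\cdot\ra$. This metric is $G$-invariant, since $e^{-D(lx)}\Ad(l)=\kappa(l)e^{-D(x)}$. It is also left-invariant on the Lie group $S\rtimes_DE$. So it is complete, and we only need to apply Lemma \ref{curv} at the identity, with the $\s_\alpha$ as blocks. Write $w=\sum w_\alpha$.

For $\nu=0$, we would have $Q_\alpha=-1$ and $Q'_\alpha=0$. The sum over $e$ in $k_4$ would then be the quadratic form in $v\wedge v'$ that has eigenvalue $\la\alpha,\alpha'\ra$ on $\s_\alpha\wedge\s_{\alpha'}$. By \eqref{acute}, for small $\varepsilon$ and some $c>0$, we thus have
\[k_2\le-\tfrac12|w|^2,\qquad k_4\le-(c-O(\beta^2))\,|v\wedge v'|^2.\]
The last term of $k_3$ is $O(\beta)|w||v\wedge v'|$. For the other two, let $J_\alpha$ be the skew part of $\nu_\alpha$; its image lies in $\mathfrak c_\alpha$. We have $Q_a=-D(a)+\bigoplus\alpha(a)J_\alpha$, and $D(a)$ is a derivation. So for $v\in\s_\alpha$ and $v'\in\s_{\alpha'}$,
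\[\delta_a(v,v')=\alpha(a)[J_\alpha v,v']+\alpha'(a)[v,J_{\alpha'}v']-(\alpha+\alpha')(a)J_{\alpha+\alpha'}[v,v'].\]
If $\alpha$ and $\alpha'$ are not proportional, the first two terms vanish. If they are, then $\alpha$ and $\alpha'$ are multiples of $\alpha+\alpha'$. Hence there is a linear map $\Theta:\bigwedge^2\s\to\s$ of norm $O(\beta)$, independent of $a$, such that
\[\la\delta_a(v,v'),z\ra=\la\Theta(v\wedge v'),\textstyle\sum_\gamma\gamma(a)z_\gamma\ra\qquad(v,v',z\in\s).\]
The first two terms of $k_3$ therefore add up to $-2\la\Theta(v\wedge v'),w\ra$. So $k_3=O(\beta)|w||v\wedge v'|$, and $k_2+k_3+k_4\le0$ for small $\beta$.

Finally, every weight is positive on $\rho^\sharp$. So the distance between the given ray and any of its $S$-translates tends to $0$, and its Busemann function is $S$-invariant. On the flat $\{1\}\times E$, it is as stated.
\end{proof}

\subsection{The stabilizers}

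The following family is modelled on the point stabilizers in a Bruhat--Tits apartment.

\begin{prop}\label{stab}
There are compact open subgroups $U_x$ of $T$, for $x\in E$, which contain $K$, satisfy $lU_xl^{-1}=U_{lx}$ for $l\in L$, and have the following properties.
\begin{enumerate}[(a)]
\item If $\rho_j(x)\le\rho_j(y)$ for all $j$, then $U_x\subseteq U_y$. Each element of $T$ lies in $U_y$ once all the $\rho_j(y)$ are large enough.
\item For each $x$, there are open subgroups $U_x^1,\dots,U_x^q$ of $U_x$ such that $U_x$ acts transitively on $\prod_jU_x/U_x^j$ and, for $y$ close to $x$,
\[U_y=U_x\cap\bigcap\{U_x^j:\rho_j(y)<\rho_j(x)\}.\]
\end{enumerate}
\end{prop}
\begin{proof}
For $m\in\R^q$ and $r\in\R$, define
\[V(m)=\bigcap_{l\in L:\ \rho_j(l0)>m_j\ \forall j}lUl^{-1},\qquad V_j(r)=T_j\cap\bigcap_{l\in L:\ \rho_j(l0)>r}lUl^{-1}.\]
These groups increase with $m$ and $r$. Let $c$ range over representatives of $L/H$. Each $W=cUc^{-1}$ is minimizing for $H$. By Theorem \ref{willis}(1), we have $W\subseteq lWl^{-1}$ whenever $l\in H$ and all $\rho_j(l)\ge0$. So, for large $k$, the compact group $V(m)$ contains $h^{-k}(\bigcap_ccUc^{-1})h^k$, and is open.

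By Theorem \ref{willis}(2) and (3), for $l\in H$ the group $T_j\cap lWl^{-1}$ depends only on $\rho_j(l)$, and increases with it. Hence $V_j(r)$ is the intersection of one such group for each coset $Hc$, namely the one given by the least value of $\rho_j(l0)$ exceeding $r$ on that coset. In particular $V_j(r)$ is compact open in $T_j$, and $[V_j(r+1):V_j(r)]=t_j$.

Let $R$ be a large constant. Put $m(x)_j=\rho_j(x)-R|\rho_j|$ and $U_x=V(m(x))$. Equivariance is clear, since $L$ permutes the roots isometrically. Property (a) follows from monotonicity and from $T=\bigcup_kh^kU_0h^{-k}$.

Fix $x$, and let $I$ be the box of those $m$ such that $0\le m(x)_j-m_j\le\rho_j(h)$ for all $j$. We claim that, if $R$ is large enough (independently of $x$),
\begin{equation}\label{facet}
V(m)\cap T_j=V_j(m_j)\qquad(m\in I).
\end{equation}
Indeed, $\Ker(\rho_j)\subseteq H$ acts cocompactly on each level hyperplane of $\rho_j$. So in each coset $Hc$, the least value of $\rho_j(l0)$ exceeding $m_j$ is attained by some $l$ with $l0$ at uniformly bounded distance from $y=x-R\rho_j^\sharp/|\rho_j|$. For $i\ne j$, the number
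\[\rho_i(y)-m(x)_i=R\big(|\rho_i|-\la\rho_i,\rho_j\ra/|\rho_j|\big)\]
tends to infinity with $R$. So this $l$ occurs in the definition of $V(m)$, which proves \eqref{facet}.

Changing one coordinate at a time, we deduce, for $m'\le m$ in $I$, that
\begin{equation}\label{index}
[V(m):V(m')]\ge\prod_j[V_j(m_j):V_j(m'_j)].
\end{equation}
For the two extreme corners of $I$, the left-hand side is $[U_x:h^{-1}U_xh]$. This index does not depend on the compact open subgroup used to compute it, so it equals $s(h)=\prod_jt_j^{\rho_j(h)}$, which is the right-hand side. By multiplicativity of indices, \eqref{index} is always an equality.

Now take $m=m(x)$ and a small $\varepsilon>0$. For $J\subseteq\{1,\dots,q\}$, let $U_x^J$ be the group obtained from $V(m)$ by decreasing $m_j$ by $\varepsilon$ for all $j\in J$, and put $U_x^j=U_x^{\{j\}}$. The set $\rho_j(L0)$ is a finite union of cosets of $\Z$. So for $y$ close to $x$ we have $U_y=U_x^J$, with $J=\{j:\rho_j(y)<\rho_j(x)\}$.

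By \eqref{facet}, $V_j(m_j)$ lies in $U_x^i$ for $i\ne j$. By \eqref{facet} and the equality in \eqref{index}, it acts transitively on $U_x/U_x^j$. Therefore $U_x$ acts transitively on $\prod_jU_x/U_x^j$. The map $U_x/U_x^J\to\prod_{j\in J}U_x/U_x^j$ is thus onto, and the equality in \eqref{index} shows that it is a bijection. This proves (b).
\end{proof}

\subsection{Gluing}

We first describe the local model. Fix $x\in E$ and nonempty finite sets $\Phi_1,\dots,\Phi_q$, and put $b_j=\rho_j\circ\pi-\rho_j(x)$. Let $Z_k$ be the quotient of $M\times\Phi_1\times\dots\times\Phi_k$ in which $(p,\phi)$ and $(p,\phi')$ are identified when $\phi_j=\phi'_j$ for all $j\le k$ such that $b_j(p)<0$. Endow it with the glued length metric, and call the copies of $M$ its {\bf sheets}.

\begin{lem}\label{model}
The space $Z_q$ is CAT(0), and every geodesic segment has a terminal subsegment contained in a sheet.
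\end{lem}
\begin{proof}
We argue by induction, starting with $Z_0=M$. The projection $Z_k\to M$ is $1$-Lipschitz and preserves lengths in each sheet, so the sheets are isometrically embedded. By \eqref{acute}, every $b_j$ is nonnegative on the ray $t\mapsto(1,x+t\rho_{k+1}^\sharp)$. So this ray belongs to all sheets of $Z_k$. Its Busemann function on $Z_k$ can thus be computed in each sheet, and is a negative multiple of $b_{k+1}$ by Proposition \ref{manifold}. Hence $C=\{b_{k+1}\ge0\}$ is closed and convex in $Z_k$.

Now $Z_{k+1}$ consists of copies of $Z_k$ glued along $C$. It is CAT(0) by Reshetnyak's theorem \cite[II.11.3]{BH}. A geodesic meets $C$ in an interval, so it has a terminal subsegment in one copy of $Z_k$.
\end{proof}

Define $X$ as the quotient of $T\times M$ in which $(n,p)$ and $(n',p)$ are identified when $n^{-1}n'\in U_{\pi(p)}$. Endow it with the length metric glued from the sheets $\{n\}\times M$. An element $g=n'l$ of $G$, with $n'\in N$ and $l\in L$, acts by
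\[g(n,p)=(n'lnl^{-1},gp).\]
This is well defined because each $U_x$ contains $K$. It is a continuous isometric action.

\begin{thm}\label{cons}
The space $X$ is proper, CAT(0) and geodesically complete, and the action of $G$ is geometric.
\end{thm}
\begin{proof}
Consider a point $(1,p)$, and put $x=\pi(p)$. For $y$ close to $x$, we have $U_y\subseteq U_x$. So a small ball about $(1,p)$ is covered by the sheets indexed by $U_x$. By Proposition \ref{stab}(b), it is isometric to a ball in the model $Z_q$, with $\Phi_j=U_x/U_x^j$. Hence $X$ is locally compact and locally CAT(0).

The fiber of $X\to E$ over $x$ is $(T/U_x)\times S$. The group $\Lambda$ is transitive on the first factor, since $N=N^\circ\Lambda K$, and it is trivial on the second. The group $N^\circ$ is trivial on the first factor and transitive on the second. So $N$ is transitive on each fiber, and $G$ acts cocompactly. In particular $X$ is complete, and thus proper.

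By Proposition \ref{stab}(a), translating the $E$-coordinate by $t\xi$, for $t\ge0$, defines a continuous semiflow on $X$. It eventually sends every compact subset into the contractible sheet $\{1\}\times M$. So $X$ is simply connected, and it is CAT(0) by the Cartan--Hadamard theorem \cite[II.4.1]{BH}. By Lemma \ref{model}, every geodesic segment ends in a sheet, where it can be prolonged.

Finally, let $(g_k)$ be a sequence moving the point $(1,(1,0))$ by bounded amounts. Since $L$ acts properly on $E$, we can suppose that $g_k\in N$. The description of the fibers shows that $(g_k)$ has bounded images in $T$ and in $N/\Lambda$. It is therefore bounded, by Lemma \ref{real}.
\end{proof}

\section{Structure of amenable CAT(0) groups}\label{s-nec}

We prove Theorem \ref{main}(2). Let the amenable group $G$ act geometrically on a proper CAT(0) space $X$. We can replace $X$ by a minimal nonempty closed convex invariant subset; this changes nothing if $X$ is geodesically complete. We can also mod out by the compact kernel, since decompositions and the conditions (AW) lift. Then $G$ has no nontrivial compact normal subgroup. We use two known results.

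\begin{thm}[Adams--Ballmann \cite{AB}]\label{ab}
An amenable LC group acting continuously and isometrically on a proper CAT(0) space fixes a point at infinity or preserves a flat (possibly a point).
\end{thm}

\begin{thm}[Caprace--Monod \cite{CM2}; see also {\cite[\S5.B]{CM3}}]\label{levi}
Let $G$ be a closed cocompact group of isometries of a proper CAT(0) space, fixing the endpoint $\xi$ of a geodesic line. Let $\xi'$ be the other endpoint, $L$ its stabilizer, and $P$ the union of the lines from $\xi'$ to $\xi$. Let $N$ consist of those $n\in G$ such that $d(nr(t),r(t))\to0$ for every ray $r$ pointing to $\xi$. Then $G=NL$, and $L$ acts cocompactly on $P$. Moreover, $N$ is transitive on the set of points joined to $\xi$ by a line.
\end{thm}

\subsection{Existence of a contracting decomposition}

If $G$ fixes no point at infinity, then it preserves a flat, and we take $(N,L)=(1,G)$. Assume otherwise. A point at infinity fixed by a cocompact group is an endpoint of a line: translate a ray back and take a limit. So there are flats $F$ of positive dimension such that $G$ fixes pointwise a nonempty open subset of $\partial F$. The dimension of flats is bounded, by properness and cocompactness; choose such an $F$ of maximal dimension.

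Take $\xi$ in this open subset, let $\xi'$ be its antipode in $\partial F$, and apply Theorem \ref{levi}. The subgroup $N$ is closed and normal. The group $K=N\cap L$ fixes $P$ pointwise, so it is compact. The set $P$ splits as $\R\times Y$; we write $y_t$ for the translate of $y\in P$ by $t$ towards $\xi$.

For $n\in N$, the function $t\mapsto d(ny_t,y_t)$ decreases to $0$. By Dini's theorem and cocompactness of $L$ on $P$, for all $C,\varepsilon>0$ there is $t$ such that
\begin{equation}\label{dini}
n\in N,\ y\in P,\ d(ny,y)\le C\quad\Longrightarrow\quad d(ny_t,y_t)\le\varepsilon.
\end{equation}
Let $t_0\ge 1$ correspond to $C=3$ and $\varepsilon=1$. Let $r$ be a ray in $P$ from $y$, making an angle at most $1/t_0$ with $\xi$. Then $d(r(t_0),y_{t_0})\le1$. By iteration and convexity,
\begin{equation}\label{cone}
n\in N,\ d(ny,y)\le3\quad\Longrightarrow\quad d(nr(t),r(t))\le3\ \text{ for all }t\ge0.
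\end{equation}
In particular, $N$ fixes all points of $\partial P$ at small angle from $\xi$.

The group $L$ preserves the splitting of $P$ and fixes a neighborhood of $\xi$ in $\partial F$. So it fixes $\partial F$ pointwise, and acts cocompactly on the parallel set $F\times Y'\subseteq P$ of $F$. Suppose that it fixes a point of $\partial Y'$. This point is an endpoint of a line $\ell$ in $Y'$, and $L$ fixes a hemisphere of $\partial(F\times\ell)$. Then $G=NL$ fixes the part of this hemisphere close to $\xi$, which contradicts the choice of $F$. So, by Theorem \ref{ab}, $L$ preserves a flat $F'$ in $Y'$. It acts geometrically on the flat $E=F\times F'$.

View $\xi$ as a unit vector of $E$, fixed by the linear parts of $L$. Choose $h\in L$ with $h0=R\xi+O(1)$, where $R$ is large. For $x\in E$ we have $h^kx=k\tau+O(1)$ as $k\to\infty$, where $\tau$ is the orthogonal projection of $h0$ on the fixed space of $\vec h$. So, for small $c>0$, the vector $\tau-c\xi$ makes an angle less than $1/t_0$ with $\xi$.

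Let $\Omega\subseteq N$ be compact, and choose $y\in E$ moved at most $3$ by every element of $\Omega$. By \eqref{cone}, the same holds for $h^kx-ck\xi$ when $k$ is large. By \eqref{dini}, $d(nh^kx,h^kx)\to0$ uniformly for $n\in\Omega$. Hence the sets $h^{-k}\Omega h^k$ are uniformly bounded, and their accumulation points fix $E$ pointwise. These accumulation points lie in $N\cap L=K$. Thus $(N,L)$ is a contracting decomposition.

\subsection{The first condition}

The compact normal subgroup $\Lambda\cap N^\circ$ is trivial. So $\Lambda$ is totally disconnected, and $S$ can be viewed as a closed normal subgroup of $G$ commuting with $\Lambda$. Choose one linear form $\rho$ on each open half-line containing a weight, and let $\s^\rho$ be the sum of the corresponding weight spaces.

\begin{lem}\label{level}
For $v\in\s^\rho$, the function $x\mapsto d(\exp(v)x,x)$ on $E$ depends only on $\rho(x)$.
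\end{lem}
\begin{proof}
Let $\rho(u)>0$, and choose $l_t\in L_1$ with $l_t0-tu$ bounded. By \eqref{norm}, $\Ad(l_t^{-1})v\to0$. So our convex function is bounded on the ray $\R_+u$, and hence is nonincreasing along every line of direction $u$. By continuity this also holds when $\rho(u)=0$, and then it holds for both $u$ and $-u$.
\end{proof}

For $v\in\s_\alpha$ and $|\alpha(l)|\le1$, the element $\exp(\Ad(l^{-1})v)$ therefore moves the point $0$ by a bounded amount. By properness, $\Ad(l^{-1})v$ is bounded. This proves (AW1), and Theorem \ref{main}(2).

\section{Geodesically complete spaces}\label{s-gc}

We keep the notation of \S\ref{s-nec}, assume that $X$ is geodesically complete, and prove (AW2). This will finish the proof of Theorem \ref{main}. There is nothing to prove unless $G$ fixes a point at infinity.

\subsection{Sheets}

Every point lies on a line ending at $\xi$. By Theorem \ref{levi}, we get $X=NP=\Lambda M$, where $M=SP$. Flowing towards $\xi$ shows that $d(ny,n'y')\ge d(y,y')$ for $y,y'\in P$ and $n,n'\in N$. So $ny\mapsto y$ defines a $1$-Lipschitz retraction $\pi:X\to P$.

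Suppose that $\lambda sy=s'y'$, with $\lambda\in\Lambda$, $s,s'\in S$ and $y,y'\in P$. Then $y=y'$, and $s'^{-1}s\lambda$ lies in a compact subgroup; projecting to $N/\Lambda$ gives $s=s'$. Hence $M$ is a closed copy of $S\times P$, and an element of $\Lambda$ that maps a point of $M$ into $M$ fixes that point.

\begin{lem}\label{sheets}
The pointwise stabilizer in $\Lambda$ of a bounded set is open. The sheets $\lambda M$ have only finitely many distinct intersections with any ball, and $M$ is convex.
\end{lem}
\begin{proof}
The first assertion is proved as in \cite[\S6]{CM1}. Let $C$ be a compact open subgroup of $\Lambda$ whose orbits have diameter less than $1$ on the $2$-neighborhood of the given set. Suppose that a point $p$ of the set is not fixed by $C$. Its projection $p'$ on the fixed set of $C$ is at distance less than $1$. Prolonging $[p',p]$, we find a point at distance $1$ from $p'$, and hence from the fixed set. This is impossible, since the circumcenter of its orbit is closer.

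If $\lambda sy$ lies in a given ball, then $y$, $\lambda s$, $s$ and $\lambda$ are successively seen to be bounded. The second assertion follows. The retraction $\lambda m\mapsto m$ from $X$ to $M$ is isometric on each sheet. By local finiteness it is $1$-Lipschitz along geodesics, so $M$ is convex.
\end{proof}

Let $|s|$ be the distance from $s$ to $1$ for a Riemannian metric on $S$. For small $s$, a power of $s$ of order $1/|s|$ lies in a fixed compact subset of $S\smallsetminus\{1\}$. So $d(sp,p)\ge c|s|$ with $c>0$, locally uniformly in $p$. Call $p\in X$ a {\bf Lipschitz point} if conversely $d(sp,p)=O(|s|)$ as $s\to1$. These points form a convex $G$-invariant set.

Let $\mu$ be a smooth probability measure on $S$ with small support, and let $p$ be the barycenter of its image under $s\mapsto s0$. Barycenters are $1$-Lipschitz for the $L^1$-Wasserstein distance \cite{St}, and the total variation of $s\mu-\mu$ is $O(|s|)$. So $p$ is a Lipschitz point, and so is $\pi(p)$. Thus $P$ contains Lipschitz points arbitrarily close to $0\in E$.

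\begin{lem}
We have $P=E$.
\end{lem}
\begin{proof}
Otherwise, let $p\in P$ be at maximal distance $\Delta>0$ from $E$. Let $z\in P$ be a Lipschitz point with $d(z,E)<\Delta$. These properties persist if we replace $(p,z)$ by $(p_t,z_t)$, with $t\ge0$.

We first note that each $\lambda\in\Lambda$ fixes $z_t$ for large $t$. Indeed, choose $l_t\in L$ with $l_t^{-1}z_t$ bounded. By \eqref{dini}, the elements $l_t^{-1}\lambda l_t$ are bounded and their accumulation points fix $P$ pointwise. By Lemma \ref{sheets}, they eventually fix any given bounded subset of $P$.

By the same lemma, the numbers $\inf\{t:\lambda p_t=p_t\}$, for $\lambda\in\Lambda$, form a countable set. Replace $(p,z)$ by $(p_t,z_t)$, for some $t>0$ outside this set. If now $\lambda$ fixes $p$, then it fixes $p_{-\varepsilon}$ for some $\varepsilon>0$, as well as $p_t$ and $z_t$ for large $t$. By convexity in the flat strip containing these points, it fixes a terminal subsegment of $[z,p]$.

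Prolong $[z,p]$ by a small length $r$, to a point $m$. For $r$ small, $m$ lies in a sheet $\lambda M$ containing $p$, so $\lambda$ fixes $p$. Then $\lambda^{-1}m$ also prolongs $[z,p]$. We can thus suppose that $m=sy$, with $s\in S$ and $y\in P$. We have $d(p,y)\le r$, so $d(sy,y)\le2r$. Hence $|s|=O(r)$ and $d(sz,z)=O(r)$. Inequality \eqref{quad} gives
\[d(z,sy)^2+d(y,sz)^2\le2d(z,y)^2+O(r^2).\]
As $d(y,sz)\ge d(y,z)$, we obtain $d(z,y)\ge d(z,p)+r-O(r^2)$. By comparison, $p$ is at distance $O(r^{3/2})$ from the point of $[z,y]$ at distance $d(z,p)$ from $z$. Convexity of $d(\cdot,E)$ along $[z,y]$ now gives $d(y,E)\ge\Delta+cr-O(r^{3/2})$, for a constant $c>0$. This contradicts the definition of $\Delta$.
\end{proof}

\subsection{The Riemannian structure}

The Lipschitz points of $E$ form a nonempty convex $L$-invariant subset, so all points of $E$ are Lipschitz. By convexity, the constants are locally uniform. It follows that the metric of $M=S\times E$ is locally bilipschitz to a product metric.

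For $v\in\s$, subadditivity in $t$ gives the existence of
\[\|v\|_x=\lim_{t\to0^+}d(\exp(tv)x,x)/t.\]
The functions of $(v,x)$ under the limit are locally uniformly bounded, convex in $x$, and locally equi-Lipschitz in $v$. So the convergence is locally uniform, and $\|v\|_x$ is convex in $x$.

Let $x_k\to x$ and $t_k\to0$. Pull back the metric $d/t_k$ to $\s\times E$ by the map $(v,a)\mapsto\exp(t_kv)(x_k+t_ka)$. Any subsequential limit $d_\infty$ is a CAT(0) metric, in which the sets $\{v\}\times E$ are flats. It satisfies $d_\infty((v,a),(v',a))=\|v-v'\|_x$, and the projection to $E$ is $1$-Lipschitz. The flat strip theorem then forces
\[d_\infty((v,a),(v',a'))^2=\|v-v'\|_x^2+|a-a'|^2.\]
A CAT(0) normed space is Euclidean, so $\|\cdot\|_x^2$ is a quadratic form $g_x$. Since $M$ is a length space, its metric is that of the continuous Riemannian metric $g_x+dx^2$.

For $v\in\s^\rho$, the number $\|v\|_x$ depends only on $\rho(x)$, by Lemma \ref{level}. It tends to $0$ when $\rho(x)\to+\infty$, by \eqref{norm}. Let $v'\in\s^\sigma$ with $\sigma\ne\rho$; these two forms are linearly independent, since both are positive on $h0$. Consider a line on which $\rho$ is constant and $\sigma$ increases. Along it, $2t\,g(v,v')+t^2g(v',v')$ is convex for every real $t$, so $g(v,v')$ is affine. It also tends to $0$ at $+\infty$, and hence vanishes. Therefore
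\[g_x=\textstyle\bigoplus_\rho g^\rho(\rho(x)).\]
The coefficients of $g^\rho$ are differences of convex functions of one variable. So they are locally Lipschitz, and have a Taylor expansion of order $2$ almost everywhere.

Let $x$ be a point at which all these expansions exist. Replacing each $g^\rho$ by its Taylor polynomial gives a smooth metric near $(1,x)$. On the ball of radius $r$, its distance agrees with $d$ up to a factor $1+o(r^2)$. Apply \eqref{quad} to the points $\exp(\pm re_1)$, $\exp(\pm re_2)$, where $e_1,e_2$ are orthonormal and span a plane of curvature $k$. The squared diagonals are $4r^2+o(r^4)$ and the squared sides are $2r^2-kr^4/3+o(r^4)$. So $k\le0$: the smooth metric has nonpositive curvature at $(1,x)$.

\subsection{The second condition}

We apply Lemma \ref{curv} at such a point, with the $\s^\rho$ as blocks. Let $\rho\ne\sigma$, and let $\tau=b\rho+b'\sigma$, with $b,b'>0$, be one of our chosen forms. Take $a,a'\in E$ with $\rho(a)=\sigma(a')=1$ and $\rho(a')=\sigma(a)=0$. For $u\in\s^\rho$, $u'\in\s^\sigma$ and $z\in\s^\tau$, put
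\[v=t(u+bz),\qquad v'=t(u'+b'z).\]
All the $w_i$ vanish, so $k_2=0$. Since $k_3$ and $k_4$ have degrees $3$ and $4$ in $t$, nonpositivity of the curvature forces $k_3=0$. The spaces $[\s^\rho,\s^\tau]$ and $[\s^\tau,\s^\sigma]$ are orthogonal to $v$ and $v'$, so $k_3=2t^3\la\delta_{ba'-b'a}(u,u'),z\ra$. As $\tau(ba'-b'a)=0$, we obtain
\begin{equation}\label{key}
b'\,[Q_\rho(r)u,u']_\tau=b\,[u,Q_\sigma(r')u']_\tau
\end{equation}
for almost every $(r,r')\in\R^2$. Here the subscript denotes the component in $\s^\tau$.

Let $\mathfrak c$ be the set of elements of $\s^\rho$ commuting with all $\s^\sigma$, for $\sigma\ne\rho$. By \eqref{key}, for almost all $r$ the operator $Q_\rho(r)$ preserves $\mathfrak c$, and it induces on $\s^\rho/\mathfrak c$ an operator independent of $r$.

For fixed $v\in\s^\rho$, the linear form $\phi_r=g^\rho(r)(v,\cdot)$ on $\mathfrak c$ is locally Lipschitz in $r$ and satisfies $\phi_r'=2\phi_r\circ Q_\rho(r)$. So if it vanishes for one $r$, it vanishes for all. Hence the orthogonal $\mathfrak d$ of $\mathfrak c$ in $\s^\rho$ does not depend on $r$, and is $L_1$-invariant. The symmetric operator $Q_\rho(r)$ preserves $\mathfrak d$, and restricts to a constant operator $Q$ on it.

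On the eigenspace of $Q$ with eigenvalue $c$, we have $g^\rho(r)=e^{2cr}g^\rho(0)$. Each $l\in L_1$ maps $g^\rho(r)$ to $g^\rho(r+\rho(l))$. It therefore commutes with $Q$, and acts on this eigenspace as a similarity of ratio $e^{-c\rho(l)}$. So the decompositions $\s_\alpha=(\mathfrak d\cap\s_\alpha)\oplus(\mathfrak c\cap\s_\alpha)$ satisfy (AW2).\qed

\section{Totally disconnected and metabelian groups}\label{s-td}

For totally disconnected groups, $S$ is trivial and the conditions (AW) are empty.

\begin{lem}\label{cartan}
Let $G$ be totally disconnected, and let $N$ be a closed normal subgroup such that $G/N$ acts geometrically on a Euclidean space. Suppose that $h$ expands $N$ and is central modulo $N$. Then $G$ has a contracting decomposition $(N,L)$, in which $h$ is the required element of $L$.
\end{lem}
\begin{proof}
Let $L$ be the set of elements whose conjugates under $\la h\ra$ form a bounded set. It is a closed subgroup \cite[Prop.~3]{W1}. With $\Omega$ as in the definition, $L\cap N$ is the compact group $K=\bigcap_kh^{-k}\Omega h^k$, and $h^{-1}$ contracts $N/K$.

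Let $g\in G$, and write $h^{-1}gh=ng$ with $n\in N$. Replacing $\Omega$ by a conjugate, we can suppose that $n\in\Omega$. Then $h^{-k}gh^k\in\Omega g$ for all $k\ge0$. An accumulation point of this sequence has all its conjugates under $\la h\ra$ in $\Omega g$, and so lies in $L\cap Ng$. Hence $G=NL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{td}]
Assume (i), and take a contracting decomposition. The image of $L$ in $\mathrm{Isom}(E)$ is discrete, hence crystallographic. So the kernel $K'$ of the action of $L$ on $E$ is compact and open in $L$. The group $N'=NK'$ is open and normal, with crystallographic quotient, and $h^{-1}$ contracts $N'/K'$. If $\Omega\supseteq K'$ is a compact open subgroup of $N'$, then $\bigcap_{k\ge0}h^k\Omega h^{-k}$ is open, and shows that $h$ expands $N'$. This gives (iii).

Assume (iii). By Lemma \ref{cartan} and Theorem \ref{cons}, to get (ii) it is enough to find an expanding element that is central modulo $N$. Let $G_1/N$ be an abelian normal subgroup of finite index in $G/N$; we can suppose that the given element $h$ lies in $G_1$. Lemma \ref{cartan} gives a decomposition $(N,L)$ of $G_1$, with $L/K$ abelian.

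Let $h=h_1,\dots,h_r$ be the conjugates of $h$ by representatives of $G/G_1$. Multiplying an expanding element by some $n\in N$ gives an expanding element, since $\Omega$ can be chosen to contain $n$. So we can suppose that $h_i\in L$. Suppose that $g\in L$ expands $N$ and that $g^{-1}$ contracts $N/K$. Choose a compact open subgroup $\Omega_i\supseteq K$ of $N$ with $h_i^{-1}\Omega_ih_i\subseteq\Omega_i$. The open subgroup $\bigcap_{k\ge0}g^k\Omega_ig^{-k}$ is conjugated into itself by both $g^{-1}$ and $h_i^{-1}$, which commute modulo $K$. Hence $gh_i$ has the same two properties as $g$. By induction, $h_1\cdots h_r$ expands $N$, and it is central modulo $N$.

That (ii) implies (i) is trivial.
\end{proof}

The first paragraph of this proof also shows that $h$ expands every closed locally elliptic normal subgroup. Indeed, such a subgroup acts trivially on $E$, and so lies in $N'$.

\begin{proof}[Proof of Corollary \ref{padic}]
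The weights lie in an open half-space if and only if some element of $\mathbf T(\Q_p)$ expands $\mathbf U(\Q_p)$. In that case, Lemma \ref{cartan} and Theorem \ref{cons} apply. Conversely, if the group is CAT(0), then some element expands the locally elliptic group $\mathbf U(\Q_p)$, and so does its component in $\mathbf T(\Q_p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{metab}]
Write $V=\overline{[G,G]}$ and $A=G/V$. A nonzero $\chi\in\Hom(A,\R)$ lies in $\Gamma(G)$ if and only if $V$ is not compactly generated as a module over the monoid $\{\chi\ge0\}$, and $\Gamma(G)$ is a closed cone \cite[\S6.3]{Co}. If $G$ is CAT(0), then some $h$ expands $V$. So $\chi(h)<0$ for all nonzero $\chi\in\Gamma(G)$.

Conversely, the hypothesis provides $h\in A$ with this last property. By \cite[Theorems 1.4 and 1.6, Corollary 1.7]{Co}, $V$ has a largest compact submodule $W$, and $V/W$ has an open polycontractable submodule $V_0$ such that the quotient $V_1$ has no nonzero finite submodule. By \cite[\S5 and \S6.3]{Co}, $V_0$ is a finite direct sum of modules, each contracted by every $a$ with $\chi(a)>0$, for some nonzero $\chi\in\Gamma(G)$. So $h^{-1}$ contracts $V_0$.

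Suppose that $V_1\ne0$. It is then an infinite module, finitely generated and additively torsion, over a finitely generated quotient $A'$ of $A$. So it has a quotient isomorphic to a nonzero ideal in a one-dimensional domain $\Z[A']/\mathfrak p$ of positive characteristic. The valuations of the fraction field restrict to elements of $\Gamma(G)$, not all zero. By the product formula, a positive combination of them vanishes, contradicting the choice of $h$. So $V_1=0$, and $h$ expands $V$. We conclude by Lemma \ref{cartan} and Theorem \ref{cons}.
\end{proof}

\section{A few examples}

\begin{ex}[The acute angle condition is needed in the construction]
Let $\lambda_1,\dots,\lambda_d:\Z^2\to\Z$ be pairwise non-proportional, and let $a\in\Z^2$ act on the $i$-th coordinate of $\Q_p^d$ by $p^{\lambda_i(a)}$. The group $\Q_p^d\rtimes\Z^2$ is CAT(0) if and only if the $\lambda_i$ lie in an open half-plane. In that case $X$ is a union of planes, branching along $d$ families of parallel lines. Suppose that two roots make an angle $\theta$. At a point where corresponding branching lines cross, the link contains a cycle of length $4(\pi-\theta)$. So the gluing is not CAT(0) if $\theta>\pi/2$.
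\end{ex}

\begin{ex}[Condition (AW1) is archimedean]\label{unip}
For $k=\R$ or $\Q_p$, let $(a,b)\in\Z^2$ act on $k^2$ by $p^a\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. For $k=\Q_p$, the semidirect product is CAT(0) by Theorem \ref{td}. For $k=\R$ it is not. Indeed, it has no nontrivial compact subgroup, so in any contracting decomposition $N$ is contracted by an element, and lies in $\R^2$. As $G/N$ has polynomial growth, $N=\R^2$. Then (AW1) fails.
\end{ex}

\begin{ex}[The remaining case]\label{dual}
Let $S$ be the Heisenberg group over the ring $\R[\epsilon]/(\epsilon^2)$. Let $(a,b)\in\R^2$ multiply its three coordinates by $e^{a(1+\epsilon)}$, $e^{b(1+\epsilon)}$ and $e^{(a+b)(1+\epsilon)}$. As in Example \ref{unip}, every contracting decomposition of $S\rtimes\R^2$ has $N=S$. Condition (AW1) holds and (AW2) fails. So this group has no geometric action on a geodesically complete CAT(0) space. We do not know whether it is CAT(0).
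\end{ex}

\end{document}
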